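\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{observation}[theorem]{Observation}

\title{Edge-decomposing graphs of polynomial minimum degree into forests}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Klimo\v{s}ov\'a and Thomass\'e proved that if the components of a forest $F$ with $m$ edges have coprime sizes, then every graph with large minimum degree and size divisible by $m$ decomposes into copies of $F$. We show that minimum degree $O(m^3)$ suffices, and that $O(m)$ suffices if the components have bounded size. The same bounds hold for every forest in $100\lceil d/L\rceil$-edge-connected graphs, where $d$ is the greatest common divisor of the component sizes and $L$ is the length of a longest bare path. This connectivity is optimal up to a constant factor. In particular, the Bar\'at--Thomassen conjecture holds with a cubic bound, where the best known bound was exponential. We also obtain a conjecture of Klimo\v{s}ov\'a and Thomass\'e: for a tree with $\ell$ leaves, edge-connectivity $200\ell$ and large minimum degree are enough.
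\end{abstract}

\section{Introduction}

Graphs are finite and simple, while multigraphs may have loops and parallel edges. A multigraph with one vertex is $k$-edge-connected for every $k$. The {\em size} $e(G)$ of $G$ is its number of edges, and an {\em $F$-decomposition} of $G$ is a partition of $E(G)$ into copies of $F$. A forest is {\em proper} if it has no isolated vertex, and {\em coprime} if the sizes of its components have greatest common divisor $1$. A path in a forest is {\em bare} if its interior vertices have degree two in the forest. Logarithms are binary.

The following statement was conjectured by Bar\'at and Thomassen~\cite{BT} and proved by Bensmail, Harutyunyan, Le, Merker and Thomass\'e~\cite{BHLMT}, building on work of Merker~\cite{Mer}.

\begin{theorem}[\cite{BHLMT}]\label{thm:BT}
For every tree $T$ of size $m$ there is $k_T$ such that all $k_T$-edge-connected graphs of size divisible by $m$ have a $T$-decomposition.
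\end{theorem}

The original bound on $k_T$ is factorial. The best bound we know of is due to Hasanvand~\cite{Has}, who showed that edge-connectivity $O(m)$ and minimum degree $2^{O(m)}$ suffice. For paths, constant edge-connectivity is enough once the degrees are large~\cite{BHLT}, and the optimal constant is $3$~\cite{KT2}. Klimo\v{s}ov\'a and Thomass\'e showed that coprime forests need no connectivity at all.

\begin{theorem}[\cite{KT1}]\label{thm:KT}
For every proper coprime forest $F$ of size $m$ there is $\delta(F)$ such that all graphs with minimum degree at least $\delta(F)$ and size divisible by $m$ have an $F$-decomposition.
\end{theorem}

Their proof applies Theorem~\ref{thm:BT} to auxiliary trees larger than $F$, so even with Hasanvand's estimate it gives nothing better than an exponential bound. In the same paper, they refuted a conjecture from~\cite{BHLT} by showing that the connectivity needed for a tree is not bounded in terms of its maximum degree. They later proposed a replacement.

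\begin{conjecture}[{\cite[Conjecture 5]{KT2}}]\label{conj:leaves}
There is a function $f$ such that, for every tree $T$ with $\ell$ leaves and $m$ edges, all $f(\ell)$-edge-connected graphs with minimum degree at least $f(m)$ and size divisible by $m$ have a $T$-decomposition.
\end{conjecture}

Throughout the paper, $F$ is a proper forest of size $m$ and maximum degree $\Delta$. We write $d$ for the greatest common divisor of the sizes of its components, $h$ for the largest of these sizes, and $L$ for the largest length of a bare path in $F$. We put $\mu=\min\{m,\,h\log(2h)\}$.

\begin{theorem}\label{thm:main}
Let $G$ be a graph with minimum degree at least $10^{10}m\mu^2$ and size divisible by $m$. If $d=1$, or if $G$ is $100\lceil d/L\rceil$-edge-connected, then $G$ has an $F$-decomposition.
\end{theorem}

A tree with $\ell$ leaves is a union of at most $2\ell-3$ bare paths, so it satisfies $\lceil d/L\rceil\le 2\ell$. This gives the last of the following consequences, and the first two are immediate.

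\begin{corollary}\label{cor:main}
Theorem~\ref{thm:KT} holds with $\delta(F)\le 10^{10}m\mu^2\le 10^{10}m^3$. Theorem~\ref{thm:BT} holds with $k_T=10^{10}m^3$. Conjecture~\ref{conj:leaves} holds, with edge-connectivity $200\ell$ and minimum degree $10^{10}m^3$.
\end{corollary}

We also show that the conjecture refuted in~\cite{KT1} fails only by a logarithm. This uses the strong thin tree theorem from a recent preprint~\cite{OAI}, stated below as Theorem~\ref{thm:thin}. Theorem~\ref{thm:main} and Corollary~\ref{cor:main} do not depend on that preprint.

\begin{theorem}\label{thm:log}
There is a constant $C$ such that Theorem~\ref{thm:main} remains true with $100\lceil d/L\rceil$ replaced by $C\Delta^2\log d$.
\end{theorem}

In Section~\ref{sec:sharp}, we show that the connectivity bounds $O(\lceil d/L\rceil)$ and $O(\ell)$ have the right order, and so does $O(\log d)$ for maximum degree three. The degree bound has the right order when $h$ is bounded. For large components we fall short of this: the least admissible minimum degree lies between $m-1$ and $O(m^3)$. We expect it to be linear, but we have not been able to prove so.

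The core of the proof is to postpone the requirement that the copies be injective. We first label the half-edges of $G$ by half-edges of $F$, subject to equations at every vertex, much as in the equitable colourings of~\cite{Mer}. At this level, half-edges can be re-paired freely, which lets us cut $G$ into highly connected parts without lowering any degree. The cutting procedure comes from~\cite{KT1}, and the re-pairing is a simple form of the wiggly edges of~\cite{KT2}. The connectivity of $G$ is used only to solve one congruence modulo $d$ at each vertex. A switching argument then turns the labelling into a decomposition.

\section{Sharpness of the bounds}\label{sec:sharp}

We view an edge as a pair of half-edges. The half-edges of a forest are called {\em darts}. The dart {\em opposite} to $a$ is the other half $\bar a$ of its edge, and the {\em fan} of a vertex is the set of darts at that vertex. If $a$ is the half at $t$ of an edge $tt'$, its {\em weight} $w(a)$ is one plus the size of the component containing $t'$ after $tt'$ is deleted. In a tree of size $m$,
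\begin{equation}\label{eq:w}
w(a)+w(\bar a)=m+1,\qquad\text{and every fan has total weight } m.
\end{equation}
A {\em labelling} of a multigraph puts a dart on every half-edge, with opposite darts on the two halves of each edge. An $F$-decomposition gives a labelling in which the multiset of darts at each vertex is a sum of fans.

The next observation is essentially the construction of~\cite{KT1}.

\begin{observation}\label{obs:lower}
Let $K\ge1$. Suppose that all $K$-edge-connected graphs of sufficiently large minimum degree and size divisible by $m$ have an $F$-decomposition. Then every residue modulo $d$ is a sum of $K$ weights of darts of $F$.
\end{observation}

\begin{proof}
Given $r$, obtain $G_1$ and $G_2$ from two huge complete graphs by deleting fewer than $m$ edges from each, and join them by a matching of size $K$. We can arrange that $e(G_1)\equiv -r \pmod m$ and that the total size is divisible by $m$. Take an $F$-decomposition and add up the weights at the vertices of $G_1$. By~\eqref{eq:w}, applied in each component of $F$, the sum of $e(G_1)$ and the $K$ weights on the matching is $0$ modulo $d$.
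\end{proof}

Let each component of $F$ be a star with $\ell\ge3$ edges, each subdivided into a path of length $L$. Then $d=\ell L$, and every weight is congruent modulo $d$ to an integer in $(-L,L]$. Sums of $K$ weights take at most $2KL$ values modulo $d$, so $K\ge d/(2L)=\ell/2$.

The complete binary tree of depth $k$ has at most $2k$ different weights, so $\binom{2k+K}{K}\ge d\ge 2^k$. For $K\le k/10$ the left side is at most $(21e)^{k/10}<2^k$. Hence $K>k/10$.

Finally, for $m\ge3$ consider $K_m$, with a perfect matching removed if $m$ is even. Its size is divisible by $m$ and its minimum degree is at least $m-2$, but it has too few vertices to contain $F$.

\section{Decomposition into forests}\label{sec:main}

In this section, we derive Theorems~\ref{thm:main} and~\ref{thm:log} from three lemmas, which are proved in the next three sections.

Let $T_1,\dots,T_s$ be the components of $F$. As in~\cite{KT1}, we string them into a tree $T$ by choosing two leaves $u_i,v_i$ of each $T_i$ and identifying $v_i$ with $u_{i+1}$. Then $T$ has the same darts as $F$, it has a bare path of length $L$, and its maximum degree is $\Delta$ whenever $d>1$. From now on, weights and fans refer to $T$, and the fans of $F$ are called {\em $F$-fans}. Every fan is an $F$-fan or a union of two $F$-fans. We fix a dart $\alpha$ at a leaf of $T$, so that $\{\alpha\}$ is a fan and $w(\alpha)=m$.

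A {\em corrector} of a graph $G$ is a labelled spanning subgraph $U$ such that, for every vertex $v$,
\begin{itemize}
\item[(i)] $\deg_{G-E(U)}v$ is even and at least $\frac12\deg_Gv-50m$,
\item[(ii)] the darts of $U$ at $v$ form a sum of fans together with at most $200m$ further darts, and
\item[(iii)] their total weight $w_U(v)$ satisfies $w_U(v)+\frac12\deg_{G-E(U)}v\equiv0\pmod d$.
\end{itemize}

\begin{lemma}\label{lem:corr}
There is a constant $C$ with the following property. Let $d>1$, and let either $K=100\lceil d/L\rceil$ or $C\Delta^2\log d\le K\le 100d$. Then every $K$-edge-connected graph of size divisible by $d$ has a corrector.
\end{lemma}

We call a labelling {\em rich} if all darts occur equally often and, at every vertex, the darts form a sum of $F$-fans in which the $F$-fan of each non-leaf of $F$ occurs at least $100m^2$ times.

\begin{lemma}\label{lem:label}
Let $G$ be a graph with minimum degree at least $10^9m^3$ and size divisible by $m$. If $d=1$ or $G$ has a corrector, then $G$ has a rich labelling.
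\end{lemma}

\begin{lemma}\label{lem:untangle}
A graph $G$ with a rich labelling can be decomposed into $e(G)/m$ copies of each of $T_1,\dots,T_s$.
\end{lemma}

To assemble the trees into forests, we use Haxell's bound on the strong chromatic number.

\begin{theorem}[Haxell~\cite{Hax}]\label{thm:haxell}
If the vertices of a graph of maximum degree at most $M/3$ are partitioned into classes of size $M$, then they can be partitioned into $M$ independent sets, each meeting every class once.
\end{theorem}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:log}]
Let $n=|V(G)|$, $M=e(G)/m$ and $\delta=10^{10}m\mu^2$. If $d>1$, let $K$ be the assumed edge-connectivity. We may suppose that $K\le100d$, since otherwise Theorem~\ref{thm:log} follows from Theorem~\ref{thm:main}.

Start with a component of $F$ containing a bare path of length $L$, and add components one at a time, each lowering the greatest common divisor, until it equals $d$. The resulting forest $F_0$ has at most $\log(2h)$ components, so its size $m_0$ is at most $\mu$. Reserve a spanning subgraph $R$ of $G$ that has minimum degree at least $10^9m_0^3$ and is $K$-edge-connected if $d>1$. A minimally $K$-edge-connected graph has at most $Kn$ edges, so we can have $e(R)\le(10^9m_0^3+100m_0)n$.

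We now greedily remove from $G-E(R)$ exactly $M$ edge-disjoint copies of each component of $F$ that is not in $F_0$. At every moment, the number of available edges is at least
\[
Mm_0-e(R)\ \ge\ 5\cdot10^9\mu^2m_0n-e(R)\ \ge\ hn .
\]
So the available edges contain a subgraph of minimum degree at least $h$, and hence the next tree. What remains of $G$ has size $Mm_0$ and contains $R$. By Lemmas~\ref{lem:corr}, \ref{lem:label} and~\ref{lem:untangle} applied to $F_0$, it decomposes into $M$ copies of each component of $F_0$.

Thus $G$ is decomposed into $M$ copies of each $T_i$. Summing degrees over the neighbours of a vertex $v$ gives $\deg v\le 2mM/\delta$. Each tree therefore shares a vertex with at most $2(h+1)mM/\delta\le M/3$ others. Theorem~\ref{thm:haxell}, applied to the intersection graph of the trees, groups them into copies of $F$.
\end{proof}

\section{Proof of Lemma~\ref{lem:corr}}

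We begin with some tools. A $2k$-edge-connected multigraph has $k$ edge-disjoint spanning trees~\cite{NW,Tut}. Call a multigraph {\em even} if all its degrees are even. A spanning tree contains a subgraph with any prescribed set of odd-degree vertices, provided this set has even cardinality. Hence two edge-disjoint spanning trees contain a connected even spanning subgraph, and such a subgraph is $2$-edge-connected.

\begin{theorem}[Singh, Lau~\cite{SL}]\label{thm:SL}
If $x$ is a convex combination of spanning trees of a multigraph, then some spanning tree has degree at most $\lceil\sum_{e\ni v}x_e\rceil+1$ at every vertex $v$.
\end{theorem}

Applying this to the averages of $j$ groups of $\theta$ trees gives the following.

\begin{corollary}\label{cor:sparse}
A multigraph with $\theta j$ edge-disjoint spanning trees has $j$ edge-disjoint spanning trees whose union has degree at most $\deg v/\theta+2j$ at every vertex $v$.
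\end{corollary}

For a function $x$ on the arcs of a digraph, its {\em boundary} $\partial x(v)$ is the sum of $x$ over the arcs leaving $v$ minus the sum over the arcs entering $v$. The next theorem is usually stated for orientations with prescribed out-degrees modulo $p$, and with connectivity $3p-2$. To pass between the two forms, reverse the arcs on which $x=0$.

\begin{theorem}[Lov\'asz, Thomassen, Wu, Zhang~\cite{LTWZ}]\label{thm:LTWZ}
Fix an orientation of a $3p$-edge-connected multigraph, and let $b$ be an integer function on its vertices whose sum is divisible by $p$. Then $\partial x\equiv b\pmod p$ for some function $x$ with values in $\{0,1\}$.
\end{theorem}

The last tool is needed only for the second choice of $K$ in Lemma~\ref{lem:corr}.

\begin{theorem}[\cite{OAI}]\label{thm:thin}
There is a constant $C_0$ such that every loopless $k$-edge-connected multigraph has a spanning tree containing at most a $C_0/k$ fraction of the edges of every cut.
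\end{theorem}

\begin{proof}[Proof of Lemma~\ref{lem:corr}]
We will choose an even integer $j\ge2$ and an integer $\theta\ge2$ so that $J=\theta j$ satisfies $4(J+1)\le K$. In particular, $J+1\le25m$.

By Corollary~\ref{cor:sparse}, $G$ has $J+1$ edge-disjoint spanning trees whose union has degrees at most $\frac12\deg_Gv+2(J+1)$. Let $U$ consist of $J$ of them and a subgraph of the last one, chosen so that $G-E(U)$ is even. Then (i) holds. Orienting each tree towards a root, we orient $U$ with all out-degrees at most $J+1$.

\medskip\noindent{\em Channels.}
Choose $j$ edge-disjoint spanning trees in $U$ whose union $S$ satisfies $\deg_Sv\le\deg_Uv/\theta+2j$. In $S$, take $j/2$ edge-disjoint connected even spanning subgraphs. We modify each such subgraph $W$ as follows; the result resembles the path-trees of~\cite{BHLT}.

Suppose three edges of $U$ with head $v$ are still present in $W$. We replace two of them, $uv$ and $u'v$, by a new unoriented edge $uu'$, keeping $W$ connected. This is possible because each component of $W-v$ sends an even number of edges to $v$. Indeed, the replacement disconnects $W$ only if the two edges are the only ones between $v$ and some component, and such pairs of edges are disjoint. We repeat this as long as we can.

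The edges of the final multigraphs $W$ are called {\em channels}. Each channel stands for a path of length one or two in $U$, and in the latter case it has a {\em middle} vertex. The channels coming from any $\lambda/2$ of the subgraphs $W$ form a loopless $\lambda$-edge-connected multigraph on $V(G)$. Each vertex is the head of at most $j$ channels of length one.

Call the half-edge at the head of an edge of $U-E(S)$ {\em spare}. The number of spare half-edges at $v$ is at least
\[
\deg_Uv-\deg_Sv-(J+1)\ \ge\ (\theta-1)\deg_Sv-(3J+1).
\]
Hence all but at most $3J+1$ of the channels with middle $v$ can be given $\theta-1$ spare half-edges of their own. We call these channels {\em supplied}.

Each channel will have a type, and a {\em state} in $\{0,\dots,c\}$ that determines its labels. There are two kinds of type.
\begin{itemize}
\item {\em Bare type}, for $L\ge3$, with $c=L-2$. Let $a_1,\dots,a_L$ be the forward darts along a bare path, so that $w(a_{i+1})=w(a_i)-1$. In state $i-1$, the first end of the channel gets $a_i$. If there is a middle, it gets $\bar a_i$ and $a_{i+1}$, which form a fan. The {\em step} of this type is $1$.
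\item {\em Type $a$}, for a dart $a$, with $c=1$. If there is a middle, its two half-edges get $a$ and $\alpha$ in one of the two orders. Otherwise, a fixed end gets $a$ or $\alpha$. The {\em step} is $w(a)$.
\end{itemize}
By~\eqref{eq:w}, raising the state by one has the following effect on weights modulo $m$: one end gains the step, the other end loses it, and the middle is unchanged. We direct the channel from the former end to the latter.

Some spare half-edges will be used to complete the darts $a$ at middle vertices to fans, independently of the states. All remaining edges of $U$ get $\alpha$ at the head. In both cases below, all but at most $m$ of the supplied channels at each vertex are completed. The darts at a vertex that lie outside complete fans then number at most
\[
(J+1)+j+(3J+1)+m\le200m,
\]
which gives (ii).

With all states equal to $0$, put $b(v)=-w_U(v)-\frac12\deg_{G-E(U)}v$. By~\eqref{eq:w}, $\sum_vb(v)\equiv-e(G)\equiv0\pmod d$. To obtain (iii), we need states such that the function ``step times state'' has boundary $b$ modulo $d$.

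\medskip\noindent{\em The case $K=100\lceil d/L\rceil$.}
Take $\theta=2$ and $j=10\lceil d/L\rceil$. If $L\ge3$, all channels have bare type, and there is nothing to complete. If $L\le2$, choose a vertex $t$ of $T$ that is adjacent to a leaf and has at most one non-leaf neighbour. The darts at $t$ pointing to leaves have weight $1$, and we use them as types. At each middle vertex, we assign them to the supplied channels in cyclic order. Every full round lacks at most one dart of the fan of $t$, and we put that dart on a spare half-edge.

Either way, all steps are $1$ and $c\ge L/3$. Replacing every channel by $c$ parallel arcs gives edge-connectivity $jc\ge3d$. Theorem~\ref{thm:LTWZ} provides the states.

\medskip\noindent{\em The case $K\ge C\Delta^2\log d$.}
Let $w_0=1$. As long as $w_i<d$, let $w_{i+1}$ be the largest weight of a dart that is at most $\Delta w_i$. The smallest weight exceeding $w_i$ is one plus a sum of at most $\Delta-1$ smaller weights, so it is at most $\Delta w_i$. Hence $w_{i+1}>w_i$, and consequently $w_{i+2}>\Delta w_i$. The sequence thus ends with $w_\nu\ge d$ for some $\nu=O(\log d)$.

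Take $\theta=\Delta$, $\lambda=2\lceil C_0\Delta\rceil$ and $j=\nu\lambda$. Then $4(J+1)\le K$ if $C$ is large. Split the channels into $\lambda$-edge-connected digraphs $\Gamma_0,\dots,\Gamma_{\nu-1}$, and give those of $\Gamma_i$ a type of step $w_i$. Each supplied channel is completed on its own $\Delta-1$ spare half-edges. By Theorem~\ref{thm:thin}, $\Gamma_i$ has a spanning tree $S_i$ containing at most a $1/(2\Delta)$ fraction of every cut.

We may assume that $\sum_vb(v)=0$. Initially let $x_i=\frac12$ on all of $\Gamma_i$, and write $y=b-\sum_iw_i\partial x_i$. We make $x_i$ integral for $i=\nu-1,\dots,0$ in turn, maintaining the following property: just before $x_i$ is treated, $y$ is the boundary of a real function on $S_i$ of absolute value at most $w_{i+1}$. At the start, $y$ is the boundary of some function on $S_{\nu-1}$. We reduce its values modulo $d$, which alters $b$ only by multiples of $d$, and the property holds.

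When we treat $x_i$, every vertex set $X$ satisfies
\[
\Bigl|\sum_{v\in X}y(v)\Bigr|\le w_{i+1}\,e_{S_i}(X,\overline X)\le \frac{w_i}{2}\,e_{\Gamma_i}(X,\overline X),
\]
where arcs are counted in both directions. By the max-flow min-cut theorem, there is $f\colon E(\Gamma_i)\to[0,1]$ with $w_i\,\partial(f-\frac12)=y$.

If $i>0$, extend $f$ to a circulation by a function $g$ on $S_{i-1}$. Round this circulation to an integral one, changing every value by less than $1$, and call the two parts of the result $x_i$ and $g'$. The new $y$ is $w_i\partial(f-x_i)=\partial\bigl(w_i(g'-g)\bigr)$, so the property is maintained.

If $i=0$, then $\partial f=b-\sum_{i'>0}w_{i'}\partial x_{i'}$ is integral. So $f$ can be rounded to $x_0$ without changing its boundary. Now $y=0$, and the $x_i$ are the required states.
\end{proof}

\section{Proof of Lemma~\ref{lem:label}}

Every multigraph has a {\em balanced} orientation, in which the in-degree and out-degree of each vertex differ by at most one. We also use two standard facts about a digraph, obtained by viewing it as a bipartite multigraph between tails and heads.
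\begin{itemize}
\item {\em Rounding.} Given values in $[0,1]$ on the arcs, there is a set of arcs whose out-degree and in-degree at every vertex are the corresponding sums of values, rounded up or down.
\item {\em Equitable colouring}~\cite{dW}. The arcs can be coloured with any given number of colours so that, at every vertex, both the outgoing and the incoming arcs are shared as evenly as possible among the colours.
\end{itemize}

We first treat highly connected multigraphs. The following lemma is a variant of results of Merker~\cite{Mer} and Hasanvand~\cite{Has}, and the use of pairs of edges in its proof follows~\cite{Mer}. We need it for multigraphs with loops, so we give the details. Put $k=10^6m^2$.

\begin{lemma}\label{lem:conn}
Every $k$-edge-connected multigraph $P$ of size divisible by $10m$ has a labelling in which the darts at each vertex $v$ form a sum of fans, with the fan of each non-leaf occurring at least $\deg v/(100m)$ times.
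\end{lemma}

\begin{proof}
Let $p=10m$, so that $k=10^4p^2$. We label with the darts of the forest $T'$ consisting of ten copies of $T$, and identify the copies at the end. Any $p$ loops at one vertex can be labelled with the $p$ edges of $T'$, which contributes every fan ten times. So we may assume that each vertex has fewer than $p$ loops. If $P$ has one vertex, no edge is left. Otherwise, all degrees are at least $k$.

Let $(X,Y)$ be a maximum cut, and let $P'$ be the bipartite subgraph formed by its edges. Call the other edges {\em interior}. By maximality, $P'$ contains at least half of every cut. Hence it is $k/2$-edge-connected and $\deg_{P'}v\ge\frac12\deg v-p$. By Corollary~\ref{cor:sparse} with $\theta=100p$, it has $11p$ edge-disjoint spanning trees whose union has degrees at most
\[
\frac{\deg v}{100p}+22p\le\frac{\deg v}{80p}.
\]
Let $R_0$ be the union of $3p$ of them. From the others, form edge-disjoint subgraphs $R_1$ and $R_2$, each a union of $2p$ edge-disjoint connected even spanning subgraphs. Let $Q$ be the rest of $P'$.

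Orient $R_1$ from $X$ to $Y$ and $R_2$ from $Y$ to $X$. Give balanced orientations to $Q$ and to the interior edges. By Theorem~\ref{thm:LTWZ}, we can orient $R_0$ so that the total out-degree of every vertex $v$ is a multiple $p\,n(v)$ of $p$. This out-degree lies between $0.49\deg v$ and $0.51\deg v$. The in-degree and out-degree of $v$ in $Q$ are at least $0.24\deg v$.

We claim that there is a set $H$ of arcs such that each vertex $v$ is the tail of exactly $n(v)$ arcs of $H$, while its in-degree $n^-(v)$ outside $H$ is divisible by $p-1$ and is at least $0.17\deg v$.

First, put into $H$ fewer than $p$ interior arcs from each side, so that on each side the number of interior arcs outside $H$ is divisible by $p-1$. Next, follow an Euler tour of each even subgraph of $R_1$ and $R_2$, ignoring the orientation, and pair consecutive edges that have a common tail. We will put exactly one arc of each pair into $H$. Vertex $v$ then still needs $n'(v)$ outgoing arcs, where
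\[
0\le n(v)-p-\frac{\deg v}{80p}\le n'(v)\le0.051\deg v .
\]
This is at most a quarter of its out-degree in $Q$. By rounding, we can take these arcs from $Q$ while using at most a quarter of the incoming arcs of $Q$ at each vertex, plus one. This gives the lower bound on $n^-(v)$.

It remains to choose an arc from each pair. Whatever we choose, the number of arcs outside $H$ with tail in $X$ is divisible by $p-1$. By the choice of interior arcs, so is the number with head in $Y$, which is $\sum_{v\in Y}n^-(v)$. Joining the two heads of each pair of $R_1$ gives a $4p$-edge-connected multigraph on $Y$. Changing the choice in a pair moves one unit of $n^-$ along the corresponding edge. By Theorem~\ref{thm:LTWZ}, we can make $n^-$ divisible by $p-1$ throughout $Y$. We treat $X$ in the same way, using $R_2$. This proves the claim.

Take a bipartition $(A,B)$ of $T'$ with a leaf $t_0$ in $B$. Colour the arcs of $H$ with the edge of $T'$ at $t_0$, and colour the other arcs equitably with the other $p-1$ edges of $T'$. An arc of colour $tt'$, where $t\in A$, gets the dart at $t$ on its tail and the dart at $t'$ on its head. At a vertex $v$, every dart at a vertex of $A$ now occurs $n(v)$ times, and every dart at a vertex of $B\setminus\{t_0\}$ occurs $n^-(v)/(p-1)$ times. Both numbers are at least $\deg v/(100m)$. The only other dart is the one at $t_0$, which is a fan by itself.
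\end{proof}

The next lemma lets us finish the incomplete fans of a corrector at all vertices simultaneously.

\begin{lemma}\label{lem:complete}
Let $P$ be a multigraph with minimum degree at least $10^4m^3$. For each vertex $v$, let $D(v)$ be a multiset containing each dart at most $q=200m$ times. Then $P$ has a labelled subgraph whose darts at each $v$ are $D(v)$ plus a sum of fans, and which avoids at least $\frac15\deg v$ half-edges at $v$.
\end{lemma}

\begin{proof}
Take a balanced orientation and colour it equitably with $4m$ colours. Let $p(v)=\lfloor\deg^+v/(4m)\rfloor$, which is at least $p_0=(q+2)m$. In each colour, $v$ has at least $p(v)$ outgoing and at most $p(v)+1$ incoming arcs. Give each of the $2m$ darts its own colour. The other colours are never used, and they account for at least $2mp(v)\ge\frac15\deg v$ half-edges at $v$.

Regard the elements of $D(v)$ as {\em requests} at $v$. To serve a request for $a$ at $v$, we take an unused arc $vu$ of the colour of $a$, put $a$ at $v$ and $\bar a$ at $u$, and request at $u$ the other darts in the fan of $\bar a$. It suffices to serve all requests.

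Put $c(a)=m-w(a)$. Write $a\to b$ if $b\ne\bar a$ lies in the fan of $\bar a$. By~\eqref{eq:w},
\[
c(b)=\sum_{a\to b}\bigl(c(a)+1\bigr).
\]
We treat the darts in increasing order of $c$, so that all requests for a dart are known when its turn comes. We show by induction that $b$ is requested at most $\lambda_bp(v)$ times at each $v$, where
\[
\lambda_b=\frac{q+(q+2)c(b)}{p_0}<1 .
\]
Suppose this holds for $a$. Spread the requests for $a$ at each vertex uniformly over its outgoing arcs of that colour, and round. This serves them all, and uses at most $\lceil\lambda_a(p(u)+1)\rceil\le\lambda_ap(u)+2$ arcs entering any vertex $u$. The number of requests for $b$ at $u$ is therefore at most
\[
q+\sum_{a\to b}\bigl(\lambda_ap(u)+2\bigr)\le\frac{p(u)}{p_0}\Bigl(q+(q+2)\sum_{a\to b}\bigl(c(a)+1\bigr)\Bigr)=\lambda_bp(u).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:label}]
Let $U$ be a corrector if $d>1$, and let $U$ have no edges if $d=1$. Put $\delta=10^9m^3$. The graph $G_1=G-E(U)$ has minimum degree at least $\delta/3$.

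We construct multigraphs $G_2,G_3,\dots$, each of which may also have one {\em stub}, that is, a half-edge without a partner. Given $G_j$, let $A_j$ be a minimal non-empty vertex set that is left by at most $8k$ edges; the whole vertex set is such a set. Let $P_j$ be formed by $A_j$ and the edges of $G_j$ with both ends in it. If $A_j$ is split into two non-empty parts, each is left by more than $8k$ edges, so more than $4k$ edges join them. Thus $P_j$ is $4k$-edge-connected, as in the cut lemma of~\cite{KT1}.

For each edge leaving $A_j$, with halves $x$ at $A_j$ and $x'$ outside, we say that $x$ is {\em tied} to $x'$. To form $G_{j+1}$, delete $A_j$, keep the half-edges $x'$ as stubs, and pair up stubs arbitrarily into new edges until at most one is left. The remaining vertices keep all their half-edges. The process ends with a partition $A_1,\dots,A_n$ of $V(G)$.

The half-edges of $G$ at $A_j$ that are not in $P_j$ are called {\em outer}. They are those of $U$, at most $8k$ tied ones, and possibly a stub. In particular, $P_j$ has minimum degree at least $\delta/3-8k-1$.

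We label $G_j$ for $j=n,\dots,1$. Once $G_{j+1}$ is labelled, each tied half-edge $x$ at $A_j$ gets the dart opposite to the one on $x'$, and a stub at $A_j$ gets $\alpha$. Any labelling of $P_j$ then completes a labelling of $G_j$. Let $r_j$ be $e(P_j)$ plus the total weight of the outer half-edges at $A_j$. By~\eqref{eq:w}, $r_j$ is congruent modulo $m$ to the total weight at $A_j$, however $P_j$ is labelled.

We check that $d$ divides $r_j$. If $d>1$, then $G_1$ is even. By induction, an even number of edges leave each $A_j$, and no $G_j$ has a stub. So the half-edges $x'$ are paired among themselves, and the darts on the tied half-edges come in opposite pairs. By~\eqref{eq:w} and (iii),
\[
r_j\equiv\sum_{v\in A_j}\Bigl(w_U(v)+\tfrac12\deg_{G_1}v\Bigr)\equiv0\pmod d .
\]

Let $\rho_j=r_j+\dots+r_n$ modulo $m$, and $\rho_{n+1}=0$. Then $\rho_1$ is congruent to the total weight of a labelling of $G$, and hence to $e(G)$. So $\rho_1=0$. By B\'ezout's identity, for each residue $\rho$ modulo $m$ that is a multiple of $d$ we can fix integers $0\le z_i(\rho)<m$ with
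\[
\sum_{i=1}^s z_i(\rho)\,e(T_i)\equiv\rho\pmod m ,
\]
and we take $z_i(0)=0$.

We now label $P_j$. By Corollary~\ref{cor:sparse}, it has a $k$-edge-connected spanning subgraph $R_j$ with degrees at most $\frac12\deg_{P_j}v+2k$. The rest of $P_j$ has minimum degree at least $\delta/7$, and the first three steps below use only this rest.
\begin{enumerate}
\item Using (ii) and Lemma~\ref{lem:complete}, complete the darts of $U$ at every vertex of $A_j$ to a sum of fans. At least $\delta/35$ half-edges outside $R_j$ remain unlabelled at each vertex.
\item Extend each tied half-edge greedily. If its dart lies at $t$ on the edge $tt'$, map the component of $T-tt'$ containing $t$ onto distinct unlabelled edges, starting at the vertex of the half-edge and allowing vertices to repeat. Label these edges accordingly. Now the darts at each vertex of $A_j$ form a sum of fans. By~\eqref{eq:w}, the number of unlabelled edges of $P_j$ is therefore $r_j$ modulo $m$.
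\item In the same greedy way, label $m+z_i(\rho_j)-z_i(\rho_{j+1})$ homomorphic copies of each $T_i$. The number of unlabelled edges becomes divisible by $m$. Label at most nine homomorphic copies of $T$ to make it divisible by $10m$.
\item Apply Lemma~\ref{lem:conn} to the unlabelled edges, which include $R_j$.
\end{enumerate}
Steps 2 and 3 use at most $8km+2m^2+9m\le9\cdot10^6m^3$ edges. Since $\delta/35>2.8\cdot10^7m^3$, they never get stuck, and they leave all degrees at least $10^7m^3$. Step 4 thus supplies the fan of every non-leaf at least $100m^2$ times at each vertex. All darts at a vertex come in fans or $F$-fans, so they form a sum of $F$-fans.

It remains to see that all darts occur equally often. Summing over $j$, the number of copies of $T_i$ from Step~3 is $nm+z_i(\rho_1)-z_i(\rho_{n+1})=nm$, for every $i$. So these copies use all darts equally often. The other darts form fans of $T$. Since $a$ and $\bar a$ occur equally often in a labelling of $G$, the fans of adjacent vertices of $T$ occur equally often in total. As $T$ is connected, all fans do, and the labelling is rich.
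\end{proof}

\section{Proof of Lemma~\ref{lem:untangle}}

As in~\cite{BHLMT}, we keep the labelling and vary only the way in which half-edges are grouped at each vertex. We remove repeated vertices by local swaps. The counting is in the style of Moser and Tardos~\cite{MT}, with swaps as in~\cite{HS} and levels as in~\cite{KS}. Its main feature is that only the two end edges of an offending walk are swapped.

\begin{proof}[Proof of Lemma~\ref{lem:untangle}]
Put $N=100m^2$. At each vertex $v$, distribute the half-edges among named {\em nodes}, so that the darts in every node form one $F$-fan. For each non-leaf $t$ of $F$, split the nodes at $v$ carrying the $F$-fan of $t$ into {\em blocks} of between $N$ and $2N$ nodes. A {\em configuration} is an assignment of half-edges to nodes that is obtained from this one by permuting half-edges with the same dart within blocks.

A configuration defines a graph on the nodes, with the same edges as $G$, which is a covering of $F$. Since $F$ is a forest, each component of this graph is a copy of some $T_i$, and there are $e(G)/m$ copies of each. A {\em clash} is a path in this graph, recorded as its sequence of edges up to reversal, whose two end nodes lie at the same vertex of $G$. A configuration without a clash gives the required decomposition. Suppose that there is no such configuration, and designate one clash in each configuration.

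Consider a clash $e_1,\dots,e_r$ that corresponds to the path $t_0\dots t_r$ of $F$. As $G$ is simple, $r\ge3$. Let $x_1$ be the half of $e_1$ whose dart is at $t_1$, and let $x_2$ be the half of $e_r$ whose dart is at $t_{r-1}$. A {\em move} consists of a clash and half-edges $y_1,y_2$, where $y_i$ has the same dart and block as $x_i$; we allow $y_i=x_i$. It can be performed in any configuration containing the clash, and it exchanges the nodes of $x_i$ and $y_i$ for $i=1,2$.

The move {\em writes} $x_1,x_2,y_1,y_2$. It {\em reads} these and both halves of $e_2,\dots,e_{r-1}$, which makes at most $2m$ half-edges. Two moves {\em interfere} if one writes a half-edge that the other reads. Consecutive moves that do not interfere can be performed in the opposite order, with the same result.

\medskip\noindent{\bf Claim.} {\em Given a move and a configuration $\tau$, at most $B=16m^2N$ moves interfere with the given move and can result in $\tau$.}

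\medskip
Consider a move resulting in $\tau$. It does not displace any half-edge having one of the darts of $e_2,\dots,e_{r-1}$, and afterwards $y_i$ occupies the former node of $x_i$. Suppose we know the path $t_0\dots t_r$, together with $y_1$ or one of $e_2,\dots,e_{r-1}$. By following the darts in $\tau$, we then recover all of $y_1,e_2,\dots,e_{r-1},y_2$. If we also know $x_1$, then we know both endvertices of $e_r$. Since $G$ is simple, this determines the move.

Fix a half-edge $z$. If the move writes $z$, we may assume by symmetry that $z\in\{x_1,y_1\}$, so that $z$ determines $t_0$ and $t_1$. There are at most $m$ choices of $t_r$ and at most $4N$ choices of $(x_1,y_1)$. If the move reads $z$ without writing it, there are at most $m^2$ choices of $\{t_0,t_r\}$ and at most $2N$ choices of $x_1$. The number of interfering moves is therefore at most $2m\cdot4mN+4\cdot2m^2N=B$. This proves the claim.

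\medskip
Fix an initial configuration. A {\em run} is a sequence of $n$ moves, each using the designated clash of the current configuration. There are at least $N^{2n}$ runs. The {\em level} of a move in a run is one more than the largest level of a later move interfering with it, or $1$ if there is none. Let $\Lambda_i$ be the set of moves of level $i$, and let $n_i=|\Lambda_i|$. Moves of the same level do not interfere. In particular they are distinct, so $\sum_in_i=n$.

The sets $\Lambda_i$ determine the run. Indeed, moves with the same clash interfere, so the first move is the one of highest level among those using the designated clash of the initial configuration. Deleting it does not change the other levels, and we repeat the argument.

We now count these sequences of sets. The number of choices for the final configuration and for $\Lambda_1$ is bounded by a constant $c$ independent of $n$. The run can be rearranged in decreasing order of level, with any order inside a level, without changing the final configuration. So the final configuration and $\Lambda_1,\dots,\Lambda_i$ determine the configuration $\tau_i$ obtained by undoing these levels. Every move of $\Lambda_{i+1}$ can result in $\tau_i$, and it interferes with some move of $\Lambda_i$. By the claim, the number of choices of $\Lambda_{i+1}$ with a given cardinality is at most
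\[
\binom{Bn_i}{n_{i+1}}\le B^{n_{i+1}}\frac{n_i^{\,n_{i+1}}}{n_{i+1}!}\le B^{n_{i+1}}e^{n_i}.
\]
There are at most $2^n$ sequences $(n_i)$, and so
\[
N^{2n}\le c\,(2eB)^n=c\,(32e\,m^2N)^n .
\]
Since $32e<100$, this fails for large $n$, a contradiction.
\end{proof}

\end{document}
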